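\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\F}{\mathbb{F}_q}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\ab}[1]{\langle #1 \rangle}

\begin{document}

\title[Waring's problem in function fields with $2k+1$ variables]{The asymptotic formula for Waring's problem in function fields with $2k+1$ variables}
\author{Claude}
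\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a finite field of characteristic $p$, and let $\widetilde{G}_q(k)$ be the number of variables from which the expected asymptotic formula holds in Waring's problem for $k$-th powers in $\F[t]$. We prove that $\widetilde{G}_q(k) \leq 2k+1$ for every $q$ and every $k \geq 3$ not divisible by $p$. If $-1$ is a $k$-th power in $\F$, we also show that $\widetilde{G}_q(k) \geq 2k$. The upper bound comes from a proof of the analogue of Hypothesis $K^*$ in every characteristic. The same estimate gives the asymptotic formula for almost all polynomials with $k+1$ variables.
\end{abstract}

\maketitle

\section{Introduction}

The circle method of Hardy and Littlewood gives an asymptotic formula for the number of ways of writing a large integer as a sum of $s$ $k$-th powers, once $s$ is large in terms of $k$. The number of variables obtained from the main conjecture in Vinogradov's mean value theorem is quadratic in $k$; see \cite{W}. It has long been understood that $2k+1$ variables would suffice if the $2k$-th moment of the Weyl sum exhibited square-root cancellation. This conjectural estimate is known as Hypothesis $K^*$. In this paper we prove its analogue over $\F[t]$ and draw the consequences for Waring's problem.

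We use the notation of Liu and Wooley \cite{LW} and Yamagishi \cite{Y}. The characteristic of $\F$ is always $p$. Let $\mathbb{J}_q^k$ and $\mathbb{J}_q^k[t]$ be the sets of sums of $k$-th powers in $\F$ and in $\F[t]$. A non-zero $n \in \mathbb{J}_q^k[t]$ is \textit{exceptional} if $k \mid \deg n$ and its leading coefficient is not in $\mathbb{J}_q^k$. Put $P = (\deg n)/k+1$ in that case, and $P = \lceil (\deg n)/k \rceil$ otherwise. With $X = P+1$ and $I_X = \{x \in \F[t] : \deg x < X\}$, let
$$
R_{s,k}(n) = \#\{ \bb{x} \in I_X^s : x_1^k + \dots + x_s^k = n \}.
$$
Let $J_\infty(n)$ count the $\bb{y} \in \F^s \setminus \{\bb{0}\}$ for which $y_1^k + \dots + y_s^k$ is the coefficient of $t^{kP}$ in $n$, and let $\mathfrak{S}_{s,k}(n)$ be the singular series, defined in Section \ref{prelim}. The expected formula is
\begin{equation}\label{asymp}
R_{s,k}(n) = \mathfrak{S}_{s,k}(n) J_\infty(n) q^{(s-k)P} + o\big(q^{(s-k)P}\big) \qquad (\deg n \to \infty).
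\end{equation}
We write $\widetilde{G}_q(k)$ for the least $s_0$ such that (\ref{asymp}) holds on $\mathbb{J}_q^k[t]$ for every $s \geq s_0$.

Kubota \cite{K} proved that $\widetilde{G}_q(k) \leq 2^k+1$ for $k<p$. Yamagishi \cite{Y} lowered this to $2k^2 - 2\lfloor \log_2 k \rfloor$, and he also treated the range $k>p$, $p \nmid k$. His Theorem 1.3 gives
$$
\widetilde{G}_q(k) \leq
\begin{cases}
2k(k - \lfloor k/p \rfloor) + O(1), & \text{if } p \nmid (k-1),\\
4k+5, & \text{if } k = p^b+1,\\
2(1-1/p)k(k-p^b) + O(k), & \text{if } k = mp^b+1,\ m>1,\ p \nmid m.
\end{cases}
$$
For cubes, Glas and Hochfilzer \cite{GH} reached seven variables whenever $p \neq 3$. Sawin \cite{S}, developing an idea of Pugin, obtained a linear bound for $p>k$ and $q$ large, which is about $4k$ when $p$ is also large. Hase-Liu \cite{HL} then established the asymptotic formula for $s>2k$ under the hypotheses
$$
p > (k-1)^2, \qquad q > (k-1)^{\frac{2s}{s-2k}} \Big( \frac{12}{5} k \cdot 100^k \Big)^{\frac{4}{s-2k}} .
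$$
Neither of the last two results applies when $k>p$, or to a fixed field as $k$ grows. Our main theorem removes both restrictions.

\begin{thm}\label{main}
Let $k \geq 3$ and $p \nmid k$. There exists $\delta_0 = \delta_0(q,k) > 0$ such that for $s \geq 2k+1$ and non-zero $n \in \mathbb{J}_q^k[t]$ we have
$$
R_{s,k}(n) = \mathfrak{S}_{s,k}(n) J_\infty(n) q^{(s-k)P} + O\big(q^{(s-k-\delta_0)P}\big).
$$
In particular, $\widetilde{G}_q(k) \leq 2k+1$.
\end{thm}

In this range $1 \ll \mathfrak{S}_{s,k}(n) J_\infty(n) \ll 1$, by \cite[Section 5]{LW} or \cite[Theorem 2.1]{Y}. Hence $R_{2k+1,k}(n)>0$ for all $n \in \mathbb{J}_q^k[t]$ of large degree. The hypothesis $p \nmid k$ loses nothing, since $R_{s,pk}(n^p) = R_{s,k}(n)$. For every odd $k$, among other cases, the bound is within one of the truth.

\begin{thm}\label{lower}
Let $k \geq 3$ and $p \nmid k$, and suppose that $-1$ is a $k$-th power in $\F$. Then $\widetilde{G}_q(k) \in \{2k, 2k+1\}$.
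\end{thm}

We do not decide between these two values. For $p>k$, Hase-Liu \cite[Proposition 2]{HL} showed under the same hypothesis on $-1$ that the formula fails for $s=2k-1$ and $s=2k$ if all $n$ of degree at most $kP$ are allowed. His example for $s=2k$ is $n=0$, which the definition of $\widetilde{G}_q(k)$ excludes.

The source of Theorem \ref{main} is the following form of Hypothesis $K^*$. Its exponent is best possible, in view of the diagonal solutions.

\begin{thm}\label{kstar}
Let $k \geq 3$, $p \nmid k$ and $\epsilon>0$. The equation
$$
x_1^k + \dots + x_k^k = y_1^k + \dots + y_k^k
$$
has $O(q^{(k+\epsilon)X})$ solutions with $x_i, y_i \in I_X$.
\end{thm}

We also consider exceptional sets. Let $\widetilde{E}_{s,k}(N,\psi)$ be the set of non-zero $n \in I_N \cap \mathbb{J}_q^k[t]$ for which the error in (\ref{asymp}) exceeds $q^{(s-k)P}/\psi(q^P)$ in absolute value. Let $\widetilde{G}_q^+(k)$ be the least $s$ for which this set has size $o(q^N)$ for some $\psi$ increasing to infinity. The bounds for $\widetilde{G}_q^+(k)$ in \cite{Y} are roughly half of those for $\widetilde{G}_q(k)$.

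\begin{thm}\label{except}
Let $k \geq 3$, $p \nmid k$, $s \geq k+1$ and $\psi(z) = z^{\delta_0/3}$. Then $|\widetilde{E}_{s,k}(N,\psi)| \ll q^{(1-\delta_0/(3k))N}$. In particular, $\widetilde{G}_q^+(k) \leq k+1$.
\end{thm}

An equation over $\F[t]$ with unknowns in $I_X$ is a system of $O(X)$ equations over $\F$. General estimates for such systems, such as B\'ezout's theorem, lose a factor exponential in $X$, and this is why geometric arguments usually require $q$ to be large. We avoid the loss by means of two counting theorems. The first bounds the number of solutions in terms of the dimensions of their tangent spaces. It is proved by the determinant method of Bombieri and Pila \cite{BP}, applied to the derivatives of the solutions. The use of Hasse derivatives as additional variables is taken from work on list decoding by Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}, and the gain comes from a divergent harmonic sum, as in Demailly's construction of jet differentials \cite{D}. In small characteristic we need a second theorem, which counts isolated solutions however large their tangent spaces are. Both proofs use compactness, and we do not compute the implicit constants.

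The paper is arranged as follows. Section \ref{prelim} sets up the circle method and treats the major arcs. The two counting theorems are proved in Sections \ref{tech} and \ref{isol}. In Section \ref{minor} we deduce Theorem \ref{kstar} and a minor arc estimate. Theorems \ref{main} and \ref{lower} are proved in Section \ref{formula}, and Theorem \ref{except} in Section \ref{slim}. Implicit constants may depend on $q$, $k$, $s$ and $\epsilon$.

\section{Preliminary}\label{prelim}

For $\alpha \in \F((1/t))$, let $\ord \alpha$ be its degree, let $\ab{\alpha} = q^{\ord \alpha}$, and let $\|\alpha\|$ be its fractional part. The order of a vector is the largest order of its entries. The group $\T = \{\ord \alpha<0\}$ carries the Haar measure of mass one. We put $e(\alpha) = \exp(2\pi i \operatorname{tr}(a_{-1})/p)$, where $a_{-1}$ is the coefficient of $t^{-1}$ in $\alpha$. For $m \geq 0$ and $h \in \F[t]$ we have the orthogonality relations \cite{K}
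\begin{equation}\label{orth}
\int_{\ord \beta<-m} e(h\beta)\, d\beta = q^{-m} \bb{1}_{\ord h<m}, \qquad
\sum_{x \in I_m} e(x\alpha) = q^m \bb{1}_{\ord \|\alpha\|<-m}.
\end{equation}
With $g(\alpha) = g_X(\alpha) = \sum_{x \in I_X} e(\alpha x^k)$, it follows that
$$
R_{s,k}(n) = \int_\T g(\alpha)^s e(-n\alpha)\, d\alpha .
$$
The major arcs $\fM = \fM_X$ are the disjoint union of the sets
$$
\{ a/d + \beta : \ord \beta < -(k-1)X - \ord d \},
$$
where $d$ is monic, $\ord a < \ord d \leq X$ and $(a,d)=1$. The minor arcs are $\fm = \fm_X = \T \setminus \fM$. We use the following case of a theorem of L\^e, Liu and Wooley.

\begin{thm}[Theorem 3.1, \cite{LLW}]
Let $p \nmid k$. There are $c_1, c_2>0$, depending on $q$ and $k$, with the following property. If $\epsilon>0$, $X$ is sufficiently large, $0<\eta \leq c_1X$ and $|g(\alpha)| \geq q^{X-\eta}$, then there are polynomials $a$ and $d$, with $d$ monic, such that $\ord d \leq \epsilon X + c_2\eta$ and $\ord(d\alpha - a) < -kX + \epsilon X + c_2\eta$.
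\end{thm}

Taking $\epsilon = 1/2$ and $\eta = \sigma X$, where $\sigma = \min\{c_1, 1/(2c_2)\}$, we obtain
\begin{equation}\label{weyl}
\sup_{\alpha \in \fm} |g(\alpha)| \ll q^{(1-\sigma)X}.
\end{equation}

For monic $d$ put
$$
S(d,a) = \ab{d}^{-1} \sum_{r \bmod d} e(ar^k/d), \qquad
A(d) = \sum_{\substack{a \bmod d \\ (a,d)=1}} S(d,a)^s e(-na/d),
$$
and $\mathfrak{S}_{s,k}(n) = \sum_d A(d)$. We need the major arcs for fewer variables than are considered in \cite{Y}, so we include the argument, which is classical \cite[Chapter 4]{V}.

\begin{thm}\label{major}
Let $k \geq 3$, $p \nmid k$ and $s \geq k+1$. For non-zero $n \in \mathbb{J}_q^k[t]$,
$$
\int_\fM g(\alpha)^s e(-n\alpha)\, d\alpha = \mathfrak{S}_{s,k}(n) J_\infty(n) q^{(s-k)P} + O\big(q^{(s-k-1/(2k))P}\big).
$$
\end{thm}

\begin{proof}
Let $\varpi \nmid a$ be irreducible. For $l \geq 2$, the substitution $r \mapsto r + \varpi^{l-1}r'$ shows that the residues prime to $\varpi$ contribute nothing to $S(\varpi^l,a)$. Thus for $l = uk+v$ with $1 \leq v \leq k$,
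\begin{equation}\label{gauss}
S(\varpi^l,a) =
\begin{cases}
\ab{\varpi}^{-u} S(\varpi,a), & \text{if } v=1,\\
\ab{\varpi}^{-u-1}, & \text{if } v \geq 2.
\end{cases}
\end{equation}
Expansion in Gauss sums gives $|S(\varpi,a)| \leq k\ab{\varpi}^{-1/2}$, and also $A(\varpi) \ll \ab{\varpi}^{(1-s)/2} \leq \ab{\varpi}^{-3/2}$ if $\varpi \nmid n$. By (\ref{gauss}) we always have $A(\varpi^l) \ll \ab{\varpi}^{-u-1} \leq \ab{\varpi}^{-l/k}$. Moreover $A(\varpi^l)=0$ unless $\varpi^{l-1} \mid n$, since $S(\varpi^l,a)$ depends only on $a \bmod \varpi$. As $A$ is multiplicative, the divisor bound yields
\begin{equation}\label{tail}
\sum_d \ab{d}^{1/k} |A(d)| \ll \ab{n}^\epsilon .
\end{equation}

On the arc about $a/d$, the value $e(\beta x^k)$ depends only on the quotient of $x$ on division by $d$. Therefore
\begin{equation}\label{factor}
g(a/d+\beta) = S(d,a) g(\beta).
\end{equation}
By (\ref{orth}), the arcs with denominator $d$ contribute $A(d)\mathcal{J}(m)$, where $m = (k-1)X + \ord d$ and
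$$
\mathcal{J}(m) = q^{-m} \#\{\bb{x} \in I_X^s : \ord(x_1^k + \dots + x_s^k - n) < m\}.
$$
Suppose $m \leq k(P-1)$, and let $\bb{y}$ be the vector of coefficients of $t^P$ in such an $\bb{x}$. The definition of $P$ rules out $\bb{y} = \bb{0}$, so $\bb{y}$ is counted by $J_\infty(n)$. If $y_i \neq 0$, the remaining $kP-m$ conditions successively determine the next $kP-m$ coefficients of $x_i$. Hence $\mathcal{J}(m) = J_\infty(n) q^{(s-k)P}$. If $m>k(P-1)$, then $\ord d > P-2k$ and trivially $\mathcal{J}(m) \ll q^{(s-k)P}$. The result now follows from (\ref{tail}).
\end{proof}

\section{Technical Lemmas}\label{tech}

Let $C$ and $X$ be positive integers. A \textit{$(C,X)$-system} consists of polynomials $\bb{F} = (F_1, \dots, F_L)$ in $\F[t][U_1, \dots, U_N]$ and a box $\cB = I_{e_1} \times \dots \times I_{e_N}$. We require $L$, $N$ and the total degrees in $\bb{U}$ to be at most $C$, and the integers $e_i \geq 0$ and the degrees in $t$ to be at most $CX$. A \textit{solution} is a zero $\bb{x} \in \cB$ of $\bb{F}$. Writing $\bb{F}'$ for the Jacobian matrix in $\bb{U}$, we define its tangent space to be the $\F$-vector space
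$$
T_{\bb{x}} = \{\bb{h} \in \cB : \bb{F}'(\bb{x})\bb{h} = \bb{0}\}.
$$

\begin{thm}\label{tangent}
For $\rho \geq 0$, a $(C,X)$-system has $O(q^{\rho+\epsilon X})$ solutions with $\dim T_{\bb{x}} \leq \rho$. The implicit constant depends only on $q$, $C$ and $\epsilon$.
\end{thm}

\subsection{Passing to a limit}\label{limit}
The following construction is used in this section and the next. Suppose we have $\delta>0$, a sequence of $(C,X_\nu)$-systems with $X_\nu \to \infty$, and sets $S_\nu$ of their solutions with $|S_\nu| \geq q^{\delta X_\nu}$. We may assume that $L$ and $N$ are constant. Let $\Sigma$ be the disjoint union of the $S_\nu$, and regard $X$ as a function on $\Sigma$. Call a subset of $\Sigma$ \textit{thin} if its density in $S_\nu$ tends to zero. Fix an ultrafilter on $\Sigma$ containing the complement of every thin set. The words \textit{almost everywhere} (a.e.) refer to this ultrafilter.

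Let $\OO$ be the ring of functions $\Sigma \to \F[t]$ of degree $O(X)$, modulo equality a.e. It is a domain, with field of fractions $\LL$, say. Call a function \textit{sparse} if it takes $q^{o(X_\nu)}$ values on $S_\nu$. The sparse functions define a subring $\OO_0$ of $\OO$, with field of fractions $\LL_0$. The coefficients of $\bb{F}$ lie in $\OO_0$, and the solutions themselves define a zero $\bb{x} \in \OO^N$ of $\bb{F}$. For non-zero $f \in \LL$ the function $\ord f$ is sparse, so $t^{\ord f} \in \LL_0$. Inequalities between functions on $\Sigma$ are understood a.e.

If $Q$ is a power of $p$, then $\OO = \bigoplus_{0 \leq b<Q} t^b \OO^Q$, where $\OO^Q$ is the ring of $Q$-th powers. The same holds for $\OO_0$, $\LL$ and $\LL_0$. In particular $\LL_0^{1/p} = \LL_0(t^{1/p})$, while $t$ is not a $p$-th power in $\LL$. By MacLane's criterion, $\LL$ is separable over $\LL_0$.

The Hasse derivatives, defined by $f(t+z) = \sum_j (D^jf)(t) z^j$, act on $\OO$ and $\OO_0$. Let $d_j$ be the transcendence degree of $\LL_0(D^i\bb{x} : i<j)$ over $\LL_0$, and let $\theta = \inf d_Q/Q$, the infimum being over powers of $p$.

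\begin{lem}\label{jets}
We have $\theta>0$ and $\liminf_j d_j/j \geq \theta$. Moreover, for each power $Q$ of $p$ there are a finite set $\mathcal{V} \subset \LL$ and elements $y_{i,l} \in \LL$ $(i \geq 1,\ 1 \leq l \leq d_Q)$ with the following property. For $j \geq 1$, each entry of $D^j\bb{x}$ is an $\LL_0$-linear combination of products
$$
v_1 \cdots v_a\, y_{i_1,l_1} \cdots y_{i_b,l_b},
$$
where $v_1, \dots, v_a \in \mathcal{V}$, $a \ll_Q j$ and $Q(i_1 + \dots + i_b) \leq j$.
\end{lem}

\begin{proof}
Write $\bb{x} = \sum_{b<Q} t^b \bb{x}_b^Q$, with powers taken entrywise, and let $\bb{z}$ be the list of entries of the $\bb{x}_b$. For $0 \leq c<Q$ we have
\begin{equation}\label{triang}
D^{Qi+c}\bb{x} = \sum_{c \leq b<Q} \binom{b}{c} t^{b-c} (D^i\bb{x}_b)^Q .
\end{equation}
This system is triangular, so $d_{Qi}$ is the transcendence degree of $\LL_0(D^h\bb{z} : h<i)$. Choose from $\bb{z}$ a separating transcendence basis $\bb{y} = (y_1, \dots, y_{d_Q})$ of $\LL_0(\bb{z})$. Each other entry $z$ satisfies an equation $G_z(\bb{y},z)=0$ over $\OO_0$ whose derivative $G_z'$ in the last variable is non-zero at $(\bb{y},z)$.

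On a set which is not thin, $\bb{x}$ is therefore determined up to $O_Q(1)$ possibilities by $\bb{y}$ and a sparse function. As $\deg y_l \leq CX/Q$, this forces $\delta \leq Cd_Q/Q$. Hence $\theta \geq \delta/C$.

Let $\mathcal{V}_0$ consist of the entries of $\bb{z}$ and the elements $G_z'(\bb{y},z)^{-1}$. Applying $D^i$ to $G_z(\bb{y},z)=0$ expresses $D^iz$ as an $\LL_0$-linear combination of products of the following kind. Each has at most $c_Q$ factors from $\mathcal{V}_0$, for a constant $c_Q$, together with factors $D^hy_l$ $(1 \leq h \leq i)$ and $D^hz$ $(1 \leq h<i)$ whose indices $h$ have sum at most $i$. By induction the factors $D^hz$ can be eliminated, leaving at most $c_Q(2i-1)$ factors from $\mathcal{V}_0$. The last assertion of the lemma follows from (\ref{triang}), on taking $y_{i,l} = (D^iy_l)^Q$ and $\mathcal{V} = \{v^Q : v \in \mathcal{V}_0\}$.

We have also shown that $d_{Q(i+1)} - d_{Qi} \leq d_Q$. Given $\eta>0$, choose $Q$ with $d_Q \leq (\theta+\eta)Q$. If $j$ is a positive multiple of $Q$ and $Q'$ is the power of $p$ in $[j,pj)$, then
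$$
d_j \geq \theta Q' - (\theta+\eta)(Q'-j) \geq (\theta - p\eta) j .
$$
Since $d_j$ is non-decreasing, $\liminf d_j/j \geq \theta$.
\end{proof}

\subsection{A determinant argument}
Fix $0<\gamma \leq 1$ and put $m = \lceil \gamma X \rceil$. Let $T_{\bb{x}}^+$ be defined like $T_{\bb{x}}$, with each $e_i$ replaced by $e_i+m$. We shall deduce Theorem \ref{tangent} from the following special case.

\begin{prop}\label{stiff}
A $(C,X)$-system has $O_{C,\gamma}(q^{\epsilon X})$ solutions with $T_{\bb{x}}^+ = \{\bb{0}\}$.
\end{prop}

We first express the condition on $T_{\bb{x}}^+$ by an identity.

\begin{lem}\label{cert}
There is an integer $c = c(C)$ such that, whenever $T_{\bb{x}}^+ = \{\bb{0}\}$, there are matrices $\Lambda \in \mathrm{GL}_N(\F[t])$ and $\Gamma$ with the following properties. The entries of $\Lambda$, $\Lambda^{-1}$ and $t^{cX}\Gamma$ are polynomials of degree at most $cX$, and
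$$
\ord \big( (\Lambda - \Gamma\bb{F}'(\bb{x}))\bb{h} \big) \leq -m \qquad (\bb{h} \in \cB).
$$
\end{lem}

\begin{proof}
Let $G$ be the matrix obtained by placing $\operatorname{diag}(t^{-e_i-m})$ above $\bb{F}'(\bb{x})$. By hypothesis $\ord(G\bb{h}) \geq 0$ for all non-zero $\bb{h} \in \F[t]^N$. As long as the leading coefficient vectors of the columns of $G$ are linearly dependent, a unimodular column operation lowers the order of one column. We thus find $\Lambda \in \mathrm{GL}_N(\F[t])$ such that the columns of $G\Lambda^{-1}$ have independent leading coefficient vectors and orders between $0$ and $O(X)$. The first $N$ rows show that $\Lambda^{-1}$, and hence $\Lambda$, has degree $O(X)$. Also, $G\Lambda^{-1}$ has a left inverse $(\Gamma_1, \Gamma_2)$ over $\F[[1/t]]$, so that
$$
\Lambda = \Gamma_1 \operatorname{diag}(t^{-e_i-m}) + \Gamma_2 \bb{F}'(\bb{x}).
$$
For $c$ large, we obtain $\Gamma$ by deleting from $\Gamma_2$ all terms of order below $-cX$.
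\end{proof}

Suppose that Proposition \ref{stiff} is false, and apply Section \ref{limit} to a sequence of counterexamples. Lemma \ref{cert}, used at each point of $\Sigma$, gives matrices $\Lambda$ and $\Gamma$ over $\LL$. We may assume $c \geq C$. Let $\bb{u}$ be the list of entries of $\bb{x}$, $\Lambda^{-1}$ and $t^{cX}\Gamma$. For $j \geq 1$ put
$$
\boldsymbol{\xi}_j = \Lambda D^j\bb{x}, \qquad \boldsymbol{\xi}_j' = (\Lambda - \Gamma\bb{F}'(\bb{x})) D^j\bb{x}.
$$
Then $\boldsymbol{\xi}_j \in \OO^N$ and $\ord \boldsymbol{\xi}_j' \leq -\gamma X$.

Let $\kappa$ be a continuous function on $(0,\infty)$ such that $\kappa(z)/z$ is non-decreasing and at least $1$, and let $\tau \geq 1$. Give each entry of $\bb{u}$ the weight $w_0$ and each entry of $\boldsymbol{\xi}_j$ the weight $w_j$, where
$$
w_0 = \frac{1}{(2C+4)\tau}, \qquad w_j = \kappa(j/\tau) - \frac{1}{2\tau} .
$$
For $i,j \geq 1$ we have
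\begin{equation}\label{weights}
w_j \geq \frac{j}{2\tau}, \qquad w_{j+1} \geq w_j + \frac{1}{\tau}, \qquad w_{i+j} \geq w_i + w_j + \frac{1}{2\tau}.
\end{equation}
A formal monomial $M$ in these entries has a weight $w(M)$ and a value in $\LL$. Let $H(Y)$ be the dimension of the $\LL_0$-span of the values of the monomials of weight at most $Y$. With $\ell(z) = -\log(1-\exp(-z))$, put
$$
Z(\kappa,\tau) = \int_0^\infty H(Y) \exp(-Y)\, dY, \qquad \mathcal{I}(\kappa) = \int_0^\infty \ell(\kappa(z))\, dz .
$$
For any set $\mathcal{M}$ of monomials with linearly independent values, we have
\begin{equation}\label{indep}
\sum_{M \in \mathcal{M}} \exp(-w(M)) \leq Z(\kappa,\tau).
\end{equation}

\begin{lem}\label{partition}
As $\tau \to \infty$, we have $\tau^{-1} \log Z(\kappa,\tau) \to \theta \mathcal{I}(\kappa)$.
\end{lem}

\begin{proof}
Choose $d_{j+1}-d_j$ entries of $D^j\bb{x}$ for each $j \geq 1$, all algebraically independent over $\LL_0$. Since $D^j\bb{x} = \Lambda^{-1}\boldsymbol{\xi}_j$, each is a sum of monomials of weight $w_0+w_j \leq \kappa(j/\tau)$. Counting their products gives
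$$
\log Z(\kappa,\tau) \geq \sum_{j \geq 1} (d_{j+1}-d_j)\, \ell(\kappa(j/\tau)).
$$
The function $\ell \circ \kappa$ is decreasing. By Lemma \ref{jets} and partial summation, the right hand side is at least $(\theta \mathcal{I}(\kappa) - o(1))\tau$.

For the upper bound fix $Q$, and give $y_{i,l}$ the weight $w_{Qi}$. By Lemma \ref{jets} and (\ref{weights}), a monomial of weight at most $Y$ is an $\LL_0$-linear combination of products $M_1M_2$. Here $M_1$ is a monomial of degree $O_Q(\tau Y)$ in $\mathcal{V}$ and the entries of $\bb{u}$ and $\Lambda$, and $M_2$ is a monomial in the $y_{i,l}$ of weight at most $Y$. There are at most $(2+\tau Y)^{O_Q(1)}$ choices for $M_1$. So for $0<\eta<1$,
$$
Z(\kappa,\tau) \ll_{Q,\eta} \tau^{O_Q(1)} \exp\Big( d_Q \sum_{i \geq 1} \ell((1-\eta)w_{Qi}) \Big).
$$
Thus $\limsup \tau^{-1}\log Z(\kappa,\tau) \leq (d_Q/Q)\, \mathcal{I}((1-\eta)\kappa)$. Now let $\eta \to 0$ and take the infimum over $Q$.
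\end{proof}

\begin{proof}[Proof of Proposition \ref{stiff}]
Use the weights attached to $\kappa_0(z) = z+z^2$. Order the monomials by weight, breaking ties lexicographically. Let $\mathcal{M}$ be the set of monomials whose value is not in the $\LL_0$-span of the values of smaller ones. This set is closed under taking divisors, and it gives equality in (\ref{indep}). Let $\mathbb{E}$ denote the average over $\mathcal{M}$ with respect to the probabilities $\exp(-w(M))/Z(\kappa_0,\tau)$. Write $a_0(M)$ for the degree of $M$ in $\bb{u}$, and $a_1(M)$ for its total degree in the $\boldsymbol{\xi}_j$. We estimate $\mathbb{E}a_1$ in two ways.

The identity $D^j(\bb{F}(\bb{x})) = \bb{0}$ expresses $\bb{F}'(\bb{x})D^j\bb{x}$ as an $\OO_0$-linear combination of products of at most $C$ factors $D^ix_l$, whose indices $i$ are less than $j$ and have sum at most $j$. Hence each entry of $\boldsymbol{\xi}_j' - \boldsymbol{\xi}_j$ is an $\LL_0$-linear combination of monomials with at most $C+1$ factors from $\bb{u}$, and with factors from the $\boldsymbol{\xi}_i$ whose indices satisfy the same conditions. By (\ref{weights}), these monomials have weight less than $w_j$.

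Let $M_1, \dots, M_H$ be the elements of $\mathcal{M}$ of weight at most $Y$. It follows that the vector $(M_i(\bb{u},\boldsymbol{\xi}'))_i$ is obtained from $(M_i(\bb{u},\boldsymbol{\xi}))_i$ by a unitriangular matrix over $\LL_0$. Partition the set where this identity holds according to $\nu$ and the value of the matrix. On some part, the functions $M_i(\bb{u},\boldsymbol{\xi})$ are linearly independent over $\F(t)$. Otherwise Cramer's rule would give a relation of degree $O(X)$ on each part, and these would combine into a relation over $\OO_0$. So we can choose $H$ points in one part at which the determinant of the values of the $M_i(\bb{u},\boldsymbol{\xi})$ is a non-zero polynomial. It equals the corresponding determinant for the $M_i(\bb{u},\boldsymbol{\xi}')$. Comparing orders, we find that
$$
\sum_{M \in \mathcal{M},\ w(M) \leq Y} \big( c\, a_0(M) - \gamma\, a_1(M) \big) \geq 0 .
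$$
Integration against $\exp(-Y)\,dY$ gives $\gamma\, \mathbb{E}a_1 \leq c\, \mathbb{E}a_0$. Since $\mathcal{M}$ is closed under taking divisors, a given entry of $\bb{u}$ has exponent at least $b$ with probability at most $\exp(-bw_0)$. Therefore $\mathbb{E}a_0 \ll \tau$, and
\begin{equation}\label{small}
\mathbb{E}a_1 \ll \tau .
\end{equation}

On the other hand, let $\eta>0$, $\beta(z) = \min\{1, z/\eta\}$ and $\kappa_\lambda = \kappa_0 + \lambda\beta$. For $0<\lambda \leq \eta^2$ the function $\kappa_\lambda(z)/z$ is non-decreasing. Passing from $\kappa_0$ to $\kappa_\lambda$ raises the weight of $M$ by at most $\lambda a_1(M)$. Hence (\ref{indep}) and Jensen's inequality give
$$
Z(\kappa_\lambda,\tau) \geq Z(\kappa_0,\tau) \exp(-\lambda\, \mathbb{E}a_1).
$$
By Lemma \ref{partition}, $\liminf \mathbb{E}a_1/\tau \geq \theta(\mathcal{I}(\kappa_0) - \mathcal{I}(\kappa_\lambda))/\lambda$. Letting $\lambda \to 0$ and using Fatou's lemma, we obtain
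$$
\liminf_{\tau \to \infty} \frac{\mathbb{E}a_1}{\tau} \geq \theta \int_\eta^\infty \frac{dz}{\exp(z+z^2)-1}.
$$
As $\theta>0$, the right hand side is unbounded as $\eta \to 0$. This contradicts (\ref{small}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
We may assume that $\rho$ is an integer with $\rho \leq C^2X$. Let $S$ be the set of solutions in question, and let $\varpi$ be irreducible of degree $\rho+Nm+1$. For $\bb{x} \in S$ we have $\dim T_{\bb{x}}^+ \leq \rho+Nm$. No non-zero $\bb{h} \in T_{\bb{x}}^+$ is divisible by $\varpi$, since otherwise $T_{\bb{x}}^+$ would contain $t^j\bb{h}/\varpi$ for $0 \leq j \leq \deg\varpi$. For a random $\bb{l} \in I_{\deg \varpi}^N$, the probability that $\varpi \mid \bb{l}\cdot\bb{h}$ for some non-zero $\bb{h} \in T_{\bb{x}}^+$ is therefore at most $1/q$.

Choose $\bb{l}$ so that this event fails for at least half of $S$, and then choose the most frequent residue $b$ of $\bb{l}\cdot\bb{x}$ modulo $\varpi$ on that half. Adjoin to the system an unknown $z \in I_{CX}$ and the equation $\bb{l}\cdot\bb{x} = b + \varpi z$. The result is a $(C',X)$-system, with $C'$ depending only on $C$, having at least $|S|/(2\ab{\varpi})$ solutions to which Proposition \ref{stiff} applies. Hence $|S| \ll q^{\rho + (N\gamma+\epsilon)X}$, and $\gamma$ is arbitrary.
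\end{proof}

\section{Isolated Solutions}\label{isol}

On equating coefficients of powers of $t$, a $(C,X)$-system defines an algebraic set over $\overline{\mathbb{F}}_q$ in the $e_1+\dots+e_N$ coefficients of the unknowns. We call a solution \textit{isolated} if it is an isolated point of this set.

\begin{thm}\label{isolated}
A $(C,X)$-system has $O(q^{\epsilon X})$ isolated solutions. The implicit constant depends only on $q$, $C$ and $\epsilon$.
\end{thm}

If there were exponentially many isolated solutions, Theorem \ref{tangent} would force their tangent spaces to be large, and it would continue to do so after we adjoin auxiliary unknowns and equations. We shall show that this makes the multiplicity of a typical solution larger than B\'ezout's theorem allows.

Suppose then that the theorem is false, and apply Section \ref{limit} to a sequence of counterexamples. If an entry of $\bb{x}$ is zero in $\OO$, we set that unknown equal to zero and delete it.

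\subsection{Rigid tuples}
By a \textit{tuple} we mean a finite list $\bb{u} = (u_1, \dots, u_N)$ of non-zero elements of $\OO$; from now on $N$ varies with the tuple. Let $\bb{F}_{\bb{u}}$ be a finite list of polynomials over $\OO_0$ generating the ideal of relations of $\bb{u}$ over $\LL_0$, and put
$$
\cB(\bb{u}) = \{\bb{h} \in \OO^N : \ord h_i \leq \ord u_i\}, \qquad
T(\bb{u}) = \{\bb{h} \in \cB(\bb{u}) : \bb{F}_{\bb{u}}'(\bb{u})\bb{h} = \bb{0}\}.
$$
We identify $T(\bb{u})$ with the set of $\LL_0$-derivations $v : \LL_0(\bb{u}) \to \LL$ such that $v(\bb{u}) \in \cB(\bb{u})$. At each point of $\Sigma$ the same conditions define a finite-dimensional $\F$-vector space. If $\bb{u}$ contains $\bb{x}$, then
\begin{equation}\label{bigT}
\dim T(\bb{u}) \geq \delta X/2 \quad \text{a.e.}
\end{equation}
Indeed, $\bb{F}_{\bb{u}}$ and the orders of the $u_i$ are sparse, so the set where (\ref{bigT}) fails is thin by Theorem \ref{tangent}, apart from a null set.

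Call $\bb{u}$ \textit{rigid} if it contains $\bb{x}$ and the restriction map $T(\bb{u}) \to T(\bb{x})$ is injective. The union of two rigid tuples is rigid, so we may speak of sufficiently large rigid tuples. Let $E$ be the union of the fields $\LL_0(\bb{u})$ with $\bb{u}$ rigid, and put
$$
W = E \cap \OO, \qquad E_0 = \LL_0E^p = \bigoplus_{0 \leq j<p} t^jE^p .
$$
Every non-zero element of $W$ is an entry of a rigid tuple.

\begin{lem}\label{linear}
Let $K$ be either $E$ or $E_0$.
\begin{enumerate}[(i)]
\item Suppose $\bb{c} \in \OO^N$ satisfies a system of linear equations over $K$, and the homogeneous system has no non-zero solution $\bb{h} \in \OO^N$ with $\ord h_i \leq \ord c_i$ for all $i$. Then $\bb{c} \in K^N$.
\item Let $V \subseteq \LL^N$ be a subspace defined over $K$, and let $e_1, \dots, e_N$ be integer-valued functions of size $O(X)$. Then $V \cap \OO^N$ has an $\OO$-basis $(\bb{v}_l)$ with entries in $K$ which is \textup{reduced} for $\bb{e}$, meaning that the vectors $(t^{-e_i}v_{l,i})_i$ have linearly independent leading coefficient vectors a.e.
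\item Every finitely generated ideal of $W$ is principal.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $K=E$, choose a rigid $\bb{u}$ such that the system is defined over $\LL_0(\bb{u})$. The hypothesis shows that $\bb{u}$ remains rigid when we adjoin the non-zero $c_i$. If $K=E_0$, write $\bb{c} = \sum_{j<p} t^j\bb{c}_j^p$ and expand the coefficients in the same way. Comparing components and taking $p$-th roots gives an equivalent linear system over $E$ for the $\bb{c}_j$. A homogeneous solution $(\bb{h}_j)$ with $\ord h_{j,i} \leq \ord c_{j,i}$ gives a homogeneous solution $\bb{h} = \sum t^j\bb{h}_j^p$ of the original system with $\ord h_i \leq \ord c_i$, so it vanishes. By the first case the $\bb{c}_j$ have entries in $E$.

(ii) At each point of $\Sigma$, order the terms of a polynomial vector by giving $t^a$ in position $i$ the degree $a-e_i$, and breaking ties by position. Take the reduced Gr\"obner basis (the Popov basis) of the module of polynomial vectors in $V$. The leading terms $t^{a_l}$ of its elements lie in distinct positions $i_l$, which are constant a.e. So the basis is reduced, and it has degree $O(X)$ because $V$ is spanned by such vectors. Let $\bb{c}$ be a basis vector with its leading term removed. Then $\ord c_{i_l}<a_l$ for every $l$, and no non-zero element of the module satisfies these inequalities. Since $t^{a_l} \in \LL_0$, part (i) applies to $\bb{c}$.

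(iii) Let $a,b \in W$ be non-zero. Applying (ii) to the line through $(a,b)$, we may divide by a common factor in $W$ and assume that $a$ and $b$ are coprime a.e. The solution of $ac_1+bc_2=1$ with $\ord c_1<\ord b$ lies in $W^2$ by (i).
\end{proof}

For rigid $\bb{u}$, apply (ii) to the kernel of $\bb{F}_{\bb{u}}'(\bb{u})$, with $e_i = \ord u_i$. We call those basis vectors $\bb{v}_l$ which lie in $\cB(\bb{u})$ the \textit{frame} of $\bb{u}$. At almost every point, the vectors $t^a\bb{v}_l$ that lie in $\cB(\bb{u})$ form a basis of $T(\bb{u})$. Let $\bb{u}^+$ be a rigid tuple containing $\bb{u}$ and the non-zero entries of its frame.

\subsection{Deformations}
Let $B_b = \F[\varepsilon_1, \dots, \varepsilon_b]/(\varepsilon_1^p, \dots, \varepsilon_b^p)$, with maximal ideal $\fn$, and let $B$ be a non-zero quotient of $B_b$. Tensor products with $B$ are over $\F$. A \textit{$B$-deformation} of $\bb{u}$ is an $\LL_0$-algebra homomorphism $\phi : \LL_0(\bb{u}) \to \LL \otimes B$ which reduces to the inclusion modulo $\fn$ and satisfies $\phi(\bb{u}) \in \cB(\bb{u}) \otimes B$. Equivalently, $\phi(\bb{u})$ is a zero of $\bb{F}_{\bb{u}}$ in $\cB(\bb{u}) \otimes B$ lifting $\bb{u}$. If $\phi \equiv \mathrm{id} + \sum \varepsilon_iv_i \pmod{\fn^2}$, we call the $v_i \in T(\bb{u})$ its \textit{tangent vectors}.

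If $\phi$ is a $B$-deformation of $\bb{u}^+$, then at almost every point
\begin{equation}\label{free}
\{\bb{h} \in \cB(\bb{u}) \otimes B : \bb{F}_{\bb{u}}'(\phi(\bb{u}))\bb{h} = \bb{0}\} = \bigoplus_{t^a\bb{v}_l \in \cB(\bb{u})} B\, t^a\phi(\bb{v}_l).
\end{equation}
Indeed, the vectors on the right belong to the left hand side, and they generate a free $B$-module because they are independent modulo $\fn$. Filtering by powers of $\fn$ shows that the left hand side has dimension at most $\dim B \cdot \dim T(\bb{u})$. So the two sides agree.

The next proof is a form of Ran's $T^1$-lifting argument \cite{Ran}.

\begin{lem}\label{lift}
Given a rigid $\bb{u}$ and $b \geq 1$, the following holds for all sufficiently large rigid $\bb{u}'$. Any $v_1, \dots, v_b \in T(\bb{u}')$ restrict to the tangent vectors of a $B_b$-deformation of $\bb{u}$.
\end{lem}

\begin{proof}
We prove this with $B_b/\fn^j$ in place of $B_b$, by induction on $j$. The case $j=2$ is trivial. Suppose it holds for some $j \geq 2$ and all rigid tuples, and let $\phi$ be the resulting $B_b/\fn^j$-deformation of $\bb{u}^+$. Lift $\phi(\bb{u})$ to $\widetilde{\bb{u}} \in \cB(\bb{u}) \otimes B_b/\fn^{j+1}$. Then
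$$
\bb{F}_{\bb{u}}(\widetilde{\bb{u}}) = \sum_{|\bb{a}|=j} \bb{o}_{\bb{a}} \boldsymbol{\varepsilon}^{\bb{a}},
$$
where all exponents $a_i$ are less than $p$. Differentiating, we get
$$
\bb{F}_{\bb{u}}'(\phi(\bb{u})) \frac{\partial \widetilde{\bb{u}}}{\partial \varepsilon_i} \equiv \sum_{|\bb{a}|=j,\ a_i \geq 1} a_i \bb{o}_{\bb{a}} \frac{\boldsymbol{\varepsilon}^{\bb{a}}}{\varepsilon_i} \pmod{\fn^j}.
$$
The right hand side vanishes modulo $\fn^{j-1}$. By (\ref{free}), used modulo $\fn^{j-1}$ and modulo $\fn^j$, the vector $\partial\widetilde{\bb{u}}/\partial\varepsilon_i$ is congruent modulo $\fn^{j-1}$ to an element of the kernel modulo $\fn^j$. Subtracting that element shows that $a_i\bb{o}_{\bb{a}} \in \bb{F}_{\bb{u}}'(\bb{u})\cB(\bb{u})$. For each $\bb{a}$, some $a_i$ is non-zero modulo $p$. Hence $\widetilde{\bb{u}}$ can be corrected to a zero of $\bb{F}_{\bb{u}}$ by an element of $\cB(\bb{u}) \otimes \fn^j$.
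\end{proof}

We next show that all such deformations have the same Taylor expansion in suitable coordinates.

\begin{lem}\label{leaf}
Let $\bb{u}$ be rigid. There are entries $\bb{y} = (y_1, \dots, y_b)$ of $\bb{u}$, with $b \geq 1$, a field $E_1$ with $E_0(\bb{u}) \subseteq E_1 \subseteq E$, and $E_0$-derivations $\partial_1, \dots, \partial_b$ of $E_1$ for which $(\partial_iy_j)$ is the identity matrix, with the following properties.
\begin{enumerate}[(i)]
\item For all sufficiently large rigid $\bb{u}'$, the map $v \mapsto v(\bb{y})$ is injective on $T(\bb{u}')$, and its image spans $\LL^b$.
\item Let $f \in E_1$, and let $\bb{u}'$ be sufficiently large in terms of $f$. Let $\phi$ be a $B_b$-deformation of $\bb{u}'$ whose tangent vectors satisfy $\det(v_j(y_i)) \neq 0$, and put $\eta_i = \phi(y_i)-y_i$. Then
$$
\phi(f) = \sum_{0 \leq \bb{j}<p} \frac{\partial_1^{j_1} \cdots \partial_b^{j_b} f}{\bb{j}!}\, \boldsymbol{\eta}^{\bb{j}} .
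$$
\end{enumerate}
\end{lem}

\begin{proof}
The space $\Omega_{E/\LL_0}$ of K\"ahler differentials is the direct limit of the spaces $\Omega_{\LL_0(\bb{u}')/\LL_0}$. So any of its elements can be evaluated on $T(\bb{u}')$ for large rigid $\bb{u}'$. Call a differential \textit{null} if it vanishes on $T(\bb{u}')$ for all large rigid $\bb{u}'$. Null differentials form an $E$-subspace.

A null differential $\omega$ pulls back to zero under every $B_a$-deformation $\phi$ of a sufficiently large rigid tuple, for any $a$. To see this, write $\omega = \sum c_i\, du_i'$ with $c_i \in \LL_0(\bb{u}')$, where $\omega$ vanishes on $T(\bb{u}')$, and let $\phi$ be defined on $(\bb{u}')^+$. Then $\bb{c}$ is orthogonal to the frame $(\bb{v}_l)$ of $\bb{u}'$, so $\phi(\bb{c})$ is orthogonal to each $\phi(\bb{v}_l)$. By (\ref{free}), $\partial\phi(\bb{u}')/\partial\varepsilon_j$ is a linear combination of the $\phi(\bb{v}_l)$. Hence $\sum \phi(c_i)\, d\phi(u_i') = 0$.

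Choose entries $y_i$ of $\bb{u}$ whose differentials form a basis for the span of the $du_i$ modulo null differentials. Let $\bb{u}'$ be large. If $v \in T(\bb{u}')$ and $v(\bb{y}) = \bb{0}$, then $v(\bb{u}) = \bb{0}$, so $v=0$ by rigidity. In particular $b \geq 1$, by (\ref{bigT}). The span of the vectors $v(\bb{y})$ is defined over $E$, since the frame of $\bb{u}'$ is. If it were not $\LL^b$, a non-trivial $E$-linear combination of the $dy_i$ would be null. This proves (i).

Let $E_1$ be the set of $f \in E$ such that $df - \sum_i (\partial_if)\, dy_i$ is null for some, necessarily unique, $\partial_if \in E$. This is a field containing $E_0(\bb{u})$, and the maps $\partial_i : E_1 \to E$ are $E_0$-derivations. For $f \in E_1$ and any $B_a$-deformation $\phi$ of a large rigid tuple, we have
\begin{equation}\label{chain}
d\phi(f) = \sum_i \phi(\partial_if)\, d\phi(y_i).
\end{equation}
Take $a=2$, apply the exterior derivative, and put $\varepsilon_1 = \varepsilon_2 = 0$. By Lemma \ref{lift}, we obtain
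$$
\sum_i \big( v(\partial_if)\, v'(y_i) - v'(\partial_if)\, v(y_i) \big) = 0
$$
for all $v,v' \in T(\bb{u}')$ when $\bb{u}'$ is large, and hence for all $v,v'$ in the $\LL$-span of $T(\bb{u}')$. By (i), every $v$ in this span with $v(\bb{y}) = \bb{0}$ therefore satisfies $v(\partial_if)=0$ for all $i$. As the span is defined over $E$, it follows that $\partial_if \in E_1$.

In the situation of (ii) we have $\LL \otimes B_b = \LL[\boldsymbol{\eta}]/(\eta_1^p, \dots, \eta_b^p)$, and (\ref{chain}) says that $\partial\phi(f)/\partial\eta_i = \phi(\partial_if)$. Iterating this identity and putting $\boldsymbol{\eta} = \bb{0}$ gives (ii).
\end{proof}

\subsection{A degree estimate}
Let $\bb{u} = (u_1, \dots, u_N)$ be rigid, put $e_i = \ord u_i$, and let $r$ be the dimension of the span of the $du_i$ in $\Omega_{E/\LL_0}$. The relations $\sum a_i\, du_i = 0$ span a subspace of $\LL^N$ defined over $E$. Let $\bb{a}_1, \dots, \bb{a}_{N-r} \in W^N$ be a basis as in Lemma \ref{linear}(ii), reduced for $-\bb{e}$, and put
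$$
m_j = \max_i (\ord a_{j,i} + e_i), \qquad \Delta(\bb{u}) = \sum_i e_i - \sum_j m_j .
$$
For a set $I$ of $r$ indices, let $\pi_I$ be the minor of $(a_{j,i})$ obtained by deleting the columns in $I$. The basis generates a saturated module, so these minors have no common factor a.e. Since it is reduced,
\begin{equation}\label{minors}
\Delta(\bb{u}) = \min_I \Big( \sum_{i \in I} e_i - \ord \pi_I \Big).
\end{equation}

\begin{prop}\label{degree}
For every rigid $\bb{u}$ we have $\Delta(\bb{u}) \geq \delta X/5$ a.e.
\end{prop}

\begin{proof}
We use the following remark twice. Over a field of characteristic $p$, consider an endomorphism of the algebra generated by $Z_1, \dots, Z_a$ with relations $Z_i^p=0$, and let $\fd$ be the determinant of its linear part. Then it multiplies $(Z_1 \cdots Z_a)^{p-1}$ by $\fd^{p-1}$, and its determinant as a linear map is $\fd^{(p-1)p^a/2}$. Indeed, both quantities are multiplicative homogeneous polynomial functions of the linear part. They are therefore powers of $\fd$, and scalar matrices determine the exponents.

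Write $\Delta = \Delta(\bb{u})$ and $E' = E_0(\bb{u})$. Fix $I_0$ with $\pi = \pi_{I_0} \neq 0$. The $du_i$ with $i \in I_0$ are independent in $\Omega_{E/\LL_0} = \Omega_{E/E_0}$, so these $u_i$ form a $p$-basis of $E'$ over $E_0$. We first show that $\pi^{1-p}E'$ has an $E_0$-basis $(f_l)$ such that
\begin{equation}\label{basis}
f_l \in W, \qquad \ord f_l \leq (p-1)\Delta .
\end{equation}

Put $Z_i = u_i \otimes 1 - 1 \otimes u_i \in E' \otimes_{E_0} E'$. As an algebra over the second factor, this ring is generated by the $Z_i$ $(i \in I_0)$ with relations $Z_i^p=0$. The linear part of any $Z_i$ is given by the expression for $du_i$ in terms of the $du_j$ $(j \in I_0)$. Thus the linear parts of the $Z_i$ $(i \in I)$ have determinant $\pm\pi_I/\pi$, and the remark gives
$$
\prod_{i \in I} Z_i^{p-1} = (\pi_I/\pi)^{p-1} \prod_{i \in I_0} Z_i^{p-1}.
$$
Apply a functional $\lambda \in \Hom_{E_0}(E',E_0)$ to the first factor, and use the identity $(y-z)^{p-1} = \sum_{j<p} y^jz^{p-1-j}$. We obtain $f_\lambda \in \pi^{1-p}E'$ such that, for every $I$,
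\begin{equation}\label{flambda}
\pi_I^{p-1} f_\lambda = \sum_{\bb{j} \in \{0, \dots, p-1\}^I} \lambda\Big( \prod_{i \in I} u_i^{j_i} \Big) \prod_{i \in I} u_i^{p-1-j_i}.
\end{equation}
The case $I=I_0$ shows that $\lambda \mapsto f_\lambda$ is an $E_0$-linear isomorphism onto $\pi^{1-p}E'$.

Call $\lambda \in \Hom_{E_0}(E',\LL)$ \textit{small} if $\lambda(\bb{u}^{\bb{j}}) \in \OO$ and $\ord \lambda(\bb{u}^{\bb{j}}) \leq \ord \bb{u}^{\bb{j}}$ for all $\bb{j} \in \{0, \dots, p-1\}^N$. These values embed $\Hom_{E_0}(E',\LL)$ in $\LL^{p^N}$ as a subspace defined over $E_0$. By Lemma \ref{linear}(ii), every small $\lambda$ is an $\OO$-linear combination of small functionals with values in $E_0$. The inclusion of $E'$ in $\LL$ is small and injective. Hence the small functionals with values in $E_0$ have no common kernel, and so they span $\Hom_{E_0}(E',E_0)$. For such a functional, (\ref{flambda}) and the coprimality of the $\pi_I$ give $f_\lambda \in \OO$, while (\ref{minors}) gives $\ord f_\lambda \leq (p-1)\Delta$. This proves (\ref{basis}).

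Now take $\bb{y}$ and $\partial_1, \dots, \partial_b$ from Lemma \ref{leaf}. Each monomial $\bb{y}^{\bb{i}}$ is an $E_0$-linear combination of the $\pi^{p-1}f_l$, and the matrix $(\partial^{\bb{j}}\bb{y}^{\bb{i}}/\bb{j}!)_{0 \leq \bb{i},\bb{j}<p}$ is unitriangular. So we can select $p^b$ of the $f_l$ with
$$
\Theta = \det\big( \partial^{\bb{j}}(\pi^{p-1}f_l)/\bb{j}! \big)_{l,\bb{j}} \neq 0 .
$$
Fix a rigid $\bb{u}'$ containing $\bb{u}$, $\pi$ and the $f_l$, so large that Lemma \ref{leaf}(ii) applies to each $\pi^{p-1}f_l$. Let $\phi$ be a $B_b$-deformation of $\bb{u}'$ with $\fd = \det(v_j(y_i)) \neq 0$. Consider the determinant of the coefficients of the selected elements $\phi(f_l) = \phi(\pi^{1-p})\phi(\pi^{p-1}f_l)$ in the basis $(\boldsymbol{\varepsilon}^{\bb{j}})$. By Lemma \ref{leaf}(ii) and the remark, it equals
$$
\Theta\, \pi^{(1-p)p^b}\, \fd^{(p-1)p^b/2}.
$$
By (\ref{basis}) and the definition of a deformation, it is an element of $\OO$ of order at most $p^b(p-1)\Delta$. It is also non-zero. Consequently any two values $\fd, \fd'$ arising in this way satisfy
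\begin{equation}\label{spread}
\ord \fd - \ord \fd' \leq 2\Delta .
\end{equation}

By Lemma \ref{lift}, the tangent vectors may be chosen freely in $T(\bb{u}'')$ for some large rigid $\bb{u}''$. At almost every point, Lemma \ref{leaf}(i) and (\ref{bigT}) show that the vectors $v(\bb{y})$ form an $\F$-space $V$ of dimension at least $\delta X/2$ which spans $\F(t)^b$. Choose $b$ vectors of $V$ whose determinant $\fd$ has the largest order. In this basis, all elements of $V$ have coordinates of order at most $0$, by Cramer's rule. Attach to a non-zero element the pair $(a,i)$, where $-a$ is the order of its coordinate vector and $i$ is the first position at which this order is attained. Exactly $\dim V$ pairs occur, including all pairs $(0,i)$. For each $i$, choose an element whose pair $(a_i,i)$ has $a_i$ maximal. Then $\sum (a_i+1) \geq \dim V$, and the determinant $\fd'$ of these elements has order $\ord \fd - \sum a_i$. Now (\ref{spread}) gives $2\Delta \geq \delta X/2 - b$, and the proposition follows.
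\end{proof}

\subsection{Multiplicities}
Let $\bb{u}$ be rigid, and work at a point of $\Sigma$. Let $R$ be the power series ring over $\F$ in the coefficients of a general element $\bb{h}$ of $\cB(\bb{u})$, and let $\fn$ now denote its maximal ideal. Let $\fa$ be the ideal generated by the coefficients of the powers of $t$ in $\bb{F}_{\bb{u}}(\bb{u}+\bb{h})$. The tangent space of $R/\fa$ is $T(\bb{u})$.

A non-zero element of $\F[t]$ is not a zero divisor in $(R/\fa)[t]$. Hence any given relation $G$ of $\bb{u}$ over $\OO_0$ satisfies $G(\bb{u}+\bb{h}) \in \fa[t]$ a.e. In particular, $\bb{u} \subseteq \bb{u}'$ gives $R \subseteq R'$ and $\fa \subseteq \fa'$, in the obvious notation. By rigidity, the ring $R_0/\fa_0$ attached to $\bb{x}$ maps onto $R/\fa$. Since our solutions are isolated, all these quotients are Artinian.

We need the following theorem of Gabber and Ramero; see also \cite[Theorem 3.3]{KST}.

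\begin{thm}[Corollary 6.5.21, \cite{GR}]\label{gabber}
If $V$ is a valuation ring of characteristic $p$, then $\Omega_{V/\mathbb{F}_p}$ is a torsion-free $V$-module.
\end{thm}

\begin{lem}\label{ghost}
For every rigid $\bb{u}$ there is a rigid $\bb{u}' \supseteq \bb{u}$ such that, a.e., the image of $\fa$ in $\fa'/\fn'\fa'$ has dimension at most $\dim R - \Delta(\bb{u})$.
\end{lem}

\begin{proof}
By Lemma \ref{linear}(iii) the localizations of $W$ at primes are valuation rings, so $\Omega_{W/\mathbb{F}_p}$ is torsion-free by Theorem \ref{gabber}. As $\OO_0 = \OO_0^p[t]$, we have $\Omega_{W/\OO_0} = \Omega_{W/\mathbb{F}_p}/W dt$. This module is also torsion-free. For if $c\,\omega = c'\,dt$ with $c \neq 0$, pairing with the derivation $d/dt : W \to \OO$ gives $c'/c \in \OO \cap E = W$, whence $\omega \in W dt$. Let $W_\infty$ and $\OO_\infty$ be the valuation rings of elements of order at most $0$ in $E$ and in $\LL_0$. The same argument, with $1/t$ in place of $t$, shows that $\Omega_{W_\infty/\OO_\infty}$ is torsion-free. Therefore the relations $\bb{a}_j$ give
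$$
\sum_i a_{j,i}\, du_i = 0 \ \text{ in } \Omega_{W/\OO_0}, \qquad
\sum_i t^{e_i-m_j}a_{j,i}\, d(t^{-e_i}u_i) = 0 \ \text{ in } \Omega_{W_\infty/\OO_\infty}.
$$

The ring $W$ is the union of the rings $\OO_0[\bb{u}']$ with $\bb{u}'$ rigid. Likewise $W_\infty$ is the union of the rings generated over $\OO_\infty$ by the elements $(t^{-\ord u_i'}u_i')^{\pm 1}$. So both identities already hold in the rings attached to some $\bb{u}'$. This means that there are a polynomial $G_j$ over $\OO_0$ in variables $\bb{U}'$, and a Laurent polynomial $\widetilde{G}_j$ over $\OO_\infty$ in the $t^{-\ord u_i'}U_i'$, which vanish at $\bb{u}'$ and whose gradients in $\bb{U}'$ satisfy
$$
\nabla G_j(\bb{u}') = (\bb{a}_j, \bb{0}) = t^{m_j} \nabla \widetilde{G}_j(\bb{u}').
$$

Put $\mathfrak{j} = \fa'/\fn'\fa'$. For a Laurent polynomial $G$ over $\LL_0$ vanishing at $\bb{u}'$, let $[G]$ be the value $G(\bb{u}'+\bb{h}')$ in $(R'/\fn'\fa')((1/t))$. It lies in $\mathfrak{j}((1/t))$ a.e., and $[HG] = H(\bb{u}')[G]$ for any Laurent polynomial $H$. Suppose also that $\nabla G(\bb{u}') = \bb{0}$. Since $\LL_0(\bb{u}')$ is separable over $\LL_0$, the conormal sequence is exact on the left. Thus some multiple $HG$ with $H(\bb{u}') \neq 0$ lies in the square of the ideal of relations, and so $[G]=0$. It follows that $[G]$ is a linear function of $\nabla G(\bb{u}')$.

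In particular $[G_j] = t^{m_j}[\widetilde{G}_j]$. But $[G_j] \in \mathfrak{j}[t]$ and $[\widetilde{G}_j] \in \mathfrak{j}[[1/t]]$, so $[G_j]$ is a polynomial of degree at most $m_j$. The gradient of each member $F$ of $\bb{F}_{\bb{u}}$ is a relation between the $du_i$, so $[F]$ is an $\F(t)$-linear combination of the $[G_j]$. The image of $\fa$ therefore lies in the span of the coefficients of the $[G_j]$. Their number is at most
$$
\sum_j (m_j+1) \leq \sum_i (e_i+1) - \Delta(\bb{u}) = \dim R - \Delta(\bb{u}). \qedhere
$$
\end{proof}

\begin{lem}\label{mixed}
Let $R$ be a power series ring in $D$ variables over an infinite field, with maximal ideal $\fn$, and let $\chi \geq 0$ be an integer. Let $\mathfrak{b}_0 \subseteq \dots \subseteq \mathfrak{b}_m$ be $\fn$-primary ideals such that the image of $\mathfrak{b}_i$ in $\mathfrak{b}_{i+1}/\fn\mathfrak{b}_{i+1}$ has dimension at most $D-\chi$ for $0 \leq i<m$. Then any $D$ elements of $\mathfrak{b}_0$ generate an ideal of colength at least $(m+1)^\chi$.
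\end{lem}

\begin{proof}
We use the mixed multiplicity $\mu(\mathfrak{c}_1, \dots, \mathfrak{c}_D)$ of $\fn$-primary ideals. It is a positive integer, it is symmetric, and it is additive in each argument with respect to products of ideals. It equals the least colength of an ideal $(f_1, \dots, f_D)$ with $f_i \in \mathfrak{c}_i$. These facts are due to Teissier and Rees; see \cite{T}, \cite{Rees} and \cite[Chapter 17]{HS}.

For $0 \leq j \leq \chi$, let $\mu_j(\mathfrak{b})$ be the mixed multiplicity of $D-\chi+j$ copies of $\mathfrak{b}$ and $\chi-j$ copies of $\fn$. Choose elements realizing $\mu_j(\mathfrak{b}_i)$ as a colength. After an invertible linear change of those chosen from $\mathfrak{b}_i$, we may assume that $j$ of them lie in $\fn\mathfrak{b}_{i+1}$. The other $D-\chi$ lie in $\mathfrak{b}_{i+1}$. By additivity,
$$
\mu_j(\mathfrak{b}_i) \geq \sum_{l=0}^j \binom{j}{l} \mu_l(\mathfrak{b}_{i+1}).
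$$
Descending induction gives $\mu_j(\mathfrak{b}_i) \geq (m-i+1)^j$. Now take $i=0$ and $j=\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isolated}]
Fix a large integer $m$. By Lemma \ref{ghost} and Proposition \ref{degree} there are rigid tuples $\bb{x} = \bb{u}_0 \subseteq \dots \subseteq \bb{u}_m$, and a point of $\Sigma$, such that the image of $\fa_i$ in $\fa_{i+1}/\fn_{i+1}\fa_{i+1}$ has dimension at most $\dim R_i - \chi$ for each $i<m$, where $\chi = \lceil \delta X/5 \rceil$. Put $D = \dim R_0 \leq C^2X$ and $\mathfrak{b}_i = \fa_i \cap R_0$.

For each variable $z$ that first appears in $R_i$, where $i \geq 1$, choose $\bar{z} \in \fn_0$ with $z - \bar{z} \in \fa_i$. This is possible because $R_0$ maps onto $R_i/\fa_i$. The substitution $z \mapsto \bar{z}$ defines a retraction $R_m \to R_0$ that maps each $\fa_i$ onto $\mathfrak{b}_i$. The ideal $\fa_i$ contains $\dim R_i - D$ elements $z - \bar{z}$. They have independent linear parts, so they are independent in $\fa_{i+1}/\fn_{i+1}\fa_{i+1}$, and the retraction kills them. Hence the image of $\mathfrak{b}_i$ in $\mathfrak{b}_{i+1}/\fn_0\mathfrak{b}_{i+1}$ has dimension at most $D-\chi$.

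The coefficient equations of the original system lie in $\mathfrak{b}_0$, have degree at most $C$, and have an isolated common zero at the origin. The same is true of $D$ general linear combinations of them over $\overline{\mathbb{F}}_q$. By B\'ezout's theorem these generate an ideal of colength at most $C^D$. Lemma \ref{mixed}, applied over $\overline{\mathbb{F}}_q$, now gives
$$
(m+1)^{\delta X/5} \leq C^{C^2X}.
$$
This is false when $m$ is large in terms of $C$ and $\delta$.
\end{proof}

\section{A bound on the minor arcs}\label{minor}

We return to Waring's problem, and assume from now on that $k \geq 3$ and $p \nmid k$.

\begin{proof}[Proof of Theorem \ref{kstar}]
We may assume $X \geq k$. For $\bb{x} \in I_X^k$, put $\Phi(\bb{x}) = x_1^k + \dots + x_k^k$, and let $\rho(\bb{x})$ be the dimension of the space of $\bb{h} \in I_X^k$ with
\begin{equation}\label{linearized}
h_1x_1^{k-1} + \dots + h_kx_k^{k-1} = 0 .
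\end{equation}
By symmetry it suffices to count the solutions of $\Phi(\bb{y}) = \Phi(\bb{x})$ with $\rho(\bb{y}) \leq \rho(\bb{x})$. For fixed $\bb{x}$ this equation is a $(k,X)$-system, and its tangent space at $\bb{y}$ has dimension $\rho(\bb{y})$ because $p \nmid k$. By Theorem \ref{tangent}, the number of solutions is therefore
$$
\ll q^{\epsilon X} \sum_{\bb{x} \in I_X^k} q^{\rho(\bb{x})} = q^{\epsilon X} U,
$$
where $U$ is the number of solutions of (\ref{linearized}) with $\bb{x}, \bb{h} \in I_X^k$.

Let $\mathcal{N}(\alpha)$ count the $x \in I_X$ with $\ord \|\alpha x^{k-1}\|<-X$. By (\ref{orth}) we have $U = \int_\T (q^X\mathcal{N}(\alpha))^k\, d\alpha$, and also
$$
\sum_{x \in I_X} \sum_{h \in I_{X-k}} e(\alpha t^ihx^{k-1}) \geq q^{X-k}\mathcal{N}(\alpha) \qquad (1 \leq i \leq k).
$$
Multiplying these inequalities and integrating gives $U \leq q^{k^2}U'$, where $U'$ counts the solutions of $\sum_i t^ih_ix_i^{k-1} = 0$ with $\bb{x} \in I_X^k$ and $\bb{h} \in I_{X-k}^k$. We classify these solutions by the value of $\bb{c} = \bb{h} - \bb{x} \in I_X^k$. For each $\bb{c}$ we obtain the $(k,X)$-system
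\begin{equation}\label{slice}
\sum_{i=1}^k t^i(x_i+c_i)x_i^{k-1} = 0, \qquad \bb{x} \in I_X^k .
\end{equation}

The form $\sum_i t^ix_i^k$ has no non-trivial zero over $\overline{\mathbb{F}}_q[t]$, because its non-zero terms have degrees that are distinct modulo $k$. Hence the projective closure of the algebraic set defined by (\ref{slice}) in the coefficients of $\bb{x}$ does not meet the hyperplane at infinity, and so it is finite. All solutions of (\ref{slice}) are therefore isolated, and by Theorem \ref{isolated} there are $O(q^{\epsilon X})$ of them. Summing over $\bb{c}$ gives $U' \ll q^{(k+\epsilon)X}$, as required.
\end{proof}

Put $\delta_0 = \min\{\sigma/2, 1/(2k)\}$, with $\sigma$ as in (\ref{weyl}).

\begin{cor}\label{minorbound}
For $s \geq 2k+1$ we have
$$
\int_\fm |g(\alpha)|^s\, d\alpha \ll q^{(s-k-\delta_0)X}.
$$
\end{cor}

\begin{proof}
By orthogonality, Theorem \ref{kstar} states that $\int_\T |g(\alpha)|^{2k}\, d\alpha \ll q^{(k+\epsilon)X}$. Take $\epsilon = \sigma/2$, and estimate the other $s-2k$ factors by (\ref{weyl}).
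\end{proof}

\section{Asymptotic Formula and $\widetilde{G}_q(k)$}\label{formula}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{major} with Corollary \ref{minorbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
It suffices to show that (\ref{asymp}) fails for $s=2k-1$. Suppose that it holds. Since $-1$ is a $k$-th power, the sums $g_X$ are real. Put $M_X = \int_{\fm_X} g_X^{2k}\, d\alpha$.

If $\deg z = X-1$, then $n=z^k$ is not exceptional and has $P=X-1$. By Theorem \ref{major},
$$
\int_{\fm_X} g_X(\alpha)^{2k-1} e(-z^k\alpha)\, d\alpha = o\big(q^{(k-1)X}\big),
$$
uniformly in $z$. Summing over $z$ gives $\int_{\fm_X} g_X^{2k-1}(g_X - g_{X-1})\, d\alpha = o(q^{kX})$. For real $a$ and $b$ we have $a^{2k} - b^{2k} \leq 2ka^{2k-1}(a-b)$, and hence
\begin{equation}\label{recursion}
M_X \leq M_{X-1} + \int_{\fm_X \cap \fM_{X-1}} g_{X-1}^{2k}\, d\alpha + o(q^{kX}).
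\end{equation}

A point of $\fm_X \cap \fM_{X-1}$ has the form $a/d+\beta$, with $\ord d<X$ and
$$
-(k-1)X \leq \ord(d\beta) < -(k-1)(X-1).
$$
We claim that $g_{X-1}(\beta) \ll \ab{\beta}^{-1/k}$. Indeed, if $j<X-1$ and $kj + \ord\beta \geq 0$, then $i = -1 - \ord\beta - (k-1)j$ satisfies $0 \leq i<j$. For $x$ of degree $j$, replacing $x$ by $x+ct^i$ changes the coefficient of $t^{-1}$ in $\beta x^k$ by a non-zero multiple of $c$. So the polynomials of degree $j$ contribute zero, which proves the claim.

Let $S^*(d) = \max_{(a,d)=1} |S(d,a)|$. By (\ref{factor}) and the claim, the integral in (\ref{recursion}) is
$$
\ll q^{(k-1)X} \sum_{\ord d<X} \ab{d}^2 S^*(d)^{2k} \leq q^{(k-1/3)X} \sum_d \ab{d}^{4/3} S^*(d)^{2k}.
$$
By (\ref{gauss}) we have $S^*(\varpi^l)^{2k} \ll \ab{\varpi}^{-2l}$, and $S^*(\varpi)^{2k} \ll \ab{\varpi}^{-3}$. The last series is therefore bounded by $\prod_\varpi (1+O(\ab{\varpi}^{-4/3}))$, which converges. Thus $M_X \leq M_{X-1} + o(q^{kX})$, and on summing we obtain $M_X = o(q^{kX})$.

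However, $\fM_X$ has measure $O(q^{(2-k)X})$, so H\"older's inequality and Theorem \ref{kstar} give $\int_{\fM_X} g_X^2\, d\alpha = o(q^X)$. Since $\int_\T g_X^2\, d\alpha = q^X$, another application of H\"older's inequality gives $M_X \gg q^{kX}$. This is a contradiction.
\end{proof}

\section{Slim Exceptional Sets}\label{slim}

\begin{proof}[Proof of Theorem \ref{except}]
Let $\mathcal{E}_P$ be the set of $n \in \widetilde{E}_{s,k}(N,\psi)$ with a given value of $P$. When $P$ is large, Theorem \ref{major} shows that each $n \in \mathcal{E}_P$ satisfies
$$
\Big| \int_\fm g(\alpha)^s e(-n\alpha)\, d\alpha \Big| \geq \frac12\, q^{(s-k-\delta_0/3)P}.
$$
Since $2s \geq 2k+1$, Bessel's inequality and Corollary \ref{minorbound} give
$$
|\mathcal{E}_P|\, q^{2(s-k-\delta_0/3)P} \ll \int_\fm |g(\alpha)|^{2s}\, d\alpha \ll q^{(2s-k-\delta_0)P}.
$$
Hence $|\mathcal{E}_P| \ll q^{(k-\delta_0/3)P}$. The theorem follows on summing over $P \leq N/k+1$.
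\end{proof}

\end{document}
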